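# White noise dispersion prevents blow-up for mass-supercritical nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $i\,du+\Delta u\circ dW+\lambda|u|^{2\sigma}u\,dt=0$ is almost surely globally well-posed for every datum in $H^1(\mathbb R^d)$ when $2/d\le\sigma\le 3/d$ and $(d-2)\sigma\le2$. Large-data global existence was previously known only for $\sigma\le 2/d$. The new range contains the three-dimensional cubic equation, the one-dimensional septic equation, and the energy-critical equation in dimensions $d\ge6$. For $H^1$ data, this settles the global existence conjecture of Belaouar, de Bouard and Debussche for every integer $\sigma$. As a consequence, an arbitrarily small white noise in the dispersion almost surely prevents collapse for the focusing cubic equation in $\mathbb R^3$.

## 1. Introduction

### 1.1. The problem and previous results

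Let $W$ be a standard real Brownian motion and let $\lambda\in\mathbb R$. The Stratonovich equation

$$i\,du+\Delta u\circ dW+\lambda|u|^{2\sigma}u\,dt=0,\qquad u(0)=\varphi,\qquad x\in\mathbb R^d, \tag{1}$$

is the limit model for fast random dispersion management [15, 7]. It conserves the $L^2$ norm but not the energy. Since $-W$ is also a Brownian motion, neither sign of $\lambda$ is defocusing.

The deterministic focusing equation has blow-up solutions when $\sigma\ge 2/d$. On the basis of Brownian scaling and one-dimensional simulations, Belaouar, de Bouard and Debussche [1] conjectured that the critical exponent for (1) is instead $4/d$. In particular, solutions should be global for $\sigma<4/d$. Further numerical support is given in [5, 14], and the problem is discussed in [18, 19].

The best previous results known to us are the following.

- De Bouard and Debussche [7] proved global well-posedness for $\sigma<2/d$.
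- Debussche and Tsutsumi [9] treated the mass-critical case $d=1$, $\sigma=2$.
- Chouk and Gubinelli [4], Duboscq and Réveillac [10], and Robert [18] developed pathwise theories. Together these cover more general modulations and mass-critical equations in higher dimensions.
- For $\sigma>2/d$ there is local well-posedness [18]. Global results require small data; see Dumont, Goubet and Mammeri [11].

Robert [18] also showed that the noise does not enlarge the range of Strichartz exponents. The preprint version of [10] (arXiv:1711.07188) announced an enlarged range and deduced the conjecture. That argument uses the comparison of $\ell^1$ and $\ell^p$ norms in the wrong direction, and the published paper treats the mass-critical equation.

### 1.2. Results

Throughout the paper we assume

$$2\le d\sigma\le 3,\qquad (d-2)\sigma\le 2. \tag{H}$$

Put $S(s)=e^{is\Delta}$, $F(z)=|z|^{2\sigma}z$ and $p=2\sigma+2$. Define $\rho\in(2,\infty)$ by $d(\frac12-\frac1\rho)=\frac2p$.

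Let $w$ be a continuous real path with $w_0=0$. A *solution driven by $w$* is a function $u\in C_tH^1\cap L^p_{t,\mathrm{loc}}W^{1,\rho}$ such that

$$u(t)=S(w_t)\varphi+i\lambda\int_0^tS(w_t-w_{t'})F(u(t'))\,dt'. \tag{2}$$

As usual, (1) means (2) with $w=W$.

**Theorem 1.** *Assume (H) and let $\varphi\in H^1(\mathbb R^d)$. Almost surely, (1) has a unique solution on $[0,\infty)$. It is adapted, conserves the $L^2$ norm, and depends continuously on the datum in the sense of Proposition 5(b). For all $q\ge1$ and $T>0$,*

$$\mathbb E\sup_{0\le t\le T}\|u(t)\|_{H^1}^q\le Ce^{CT}\big(1+\|\varphi\|_{H^1}\big)^q, \tag{3}$$

*where $C$ depends only on $d,\sigma,\lambda,q$ and $\|\varphi\|_2$.*

For integer $\sigma$, the condition $\sigma<4/d$ is equivalent to $d\sigma\le3$. Theorem 1 covers both cases that were open, $(d,\sigma)=(3,1)$ and $(1,3)$. It therefore completes the proof of the conjectured global existence, in $H^1$, for all integer $\sigma$. For $d\ge6$ it covers every power from the mass-critical to the energy-critical one, both included.

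**Corollary 2.** *Assume (H). Let $\varphi\in H^1$, let $\gamma\in L^2_{\rm loc}([0,\infty))$ be real and deterministic, and let $\varepsilon\ne0$. Then the solution driven by $w_t=\int_0^t\gamma+\varepsilon W_t$ is almost surely global. In particular, for every $\varepsilon\neq0$ and every datum in $H^1(\mathbb R^3)$, the solution of*

$$i\,du+\Delta u\,dt+\varepsilon\Delta u\circ dW+|u|^2u\,dt=0$$

*is almost surely global.*

By contrast, a noisy real potential, which also conserves mass, causes blow-up with positive probability in supercritical equations [8].

**Corollary 3.** *Let $(d,\sigma)=(3,1)$ or $(1,3)$, let $\varphi\in H^2$, and let $T>0$. Let $m$ be a real process with locally integrable paths such that $\varepsilon\int_0^{t/\varepsilon^2}m$ converges in law to $W$ in $C([0,T])$ as $\varepsilon\to0$. Then, with probability tending to $1$, the $H^2$ solution of*

$$i\partial_tu^\varepsilon+\varepsilon^{-1}m(t/\varepsilon^2)\Delta u^\varepsilon+\lambda F(u^\varepsilon)=0,\qquad u^\varepsilon(0)=\varphi,$$

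*exists on $[0,T]$. If $u^\varepsilon$ is set to zero on the complementary event, it converges in law in $C([0,T];H^2)$ to the solution of (1).*

We do not prove the whole conjecture. Non-integer powers in $(3/d,4/d)$, energy-supercritical powers, data that lie only in $L^2$, and blow-up for $\sigma\ge4/d$ are not treated. The null set in Theorem 1 may depend on $\varphi$.

### 1.3. Method

Rescaling frequency $N$ to frequency $1$, at fixed mass, replaces $\lambda$ by $\lambda N^{d\sigma-4}$. A collapsing solution therefore enters a regime of fast dispersion management. Our method resembles the averaging idea of Campos, Murphy and Van Hoose [2, Section 4]: take the accumulated dispersion as the time variable, then integrate by parts to replace an oscillating term by its small primitive.

Here the Jacobian of the time change is Brownian local time, as in [18], and the integration by parts is Itô's formula. We apply it to scalar functionals of the solution, twice.

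1. The first application bounds the time that the nonlinear solution spends concentrated. The bound holds on an interval whose length depends only on the mass.
2. The second removes the leading term in the growth of $\|\nabla u\|_2^2$. The first bound controls what remains.

It follows that, with high probability, doubling $\|\nabla u\|_2$ from $N$ to $2N$ takes a time bounded below independently of large $N$.

The correctors are in the spirit of perturbed test functions [16], the Itô–Tanaka trick [12] and modified energies [6]. The iteration over stopping times follows [7, 9].

### 1.4. Standard tools

Write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, $\beta=d\sigma$ and $\theta(r)=d(\frac12-\frac1r)$. For $2\le r\le\infty$ we have the dispersive estimate

$$\|S(s)f\|_r\lesssim|s|^{-\theta(r)}\|f\|_{r'}. \tag{4}$$

Suppose that $0<\theta=\theta(r)\le1$, and that $r<\infty$ or $d=1$. The Gagliardo–Nirenberg and Strichartz inequalities [3, 13] give

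$$\|f\|_r\lesssim\|f\|_2^{1-\theta}\|\nabla f\|_2^\theta,\qquad \|S(s)f\|_{L_s^{2/\theta}(\mathbb R;L^r)}\lesssim\|f\|_2. \tag{5}$$

We also use Itô's formula, the strong Markov property, the Cameron–Martin theorem, and the joint continuity of Brownian local time [17].

## 2. Pathwise local theory

This section combines the occupation density argument of [18] with the contraction arguments of Kato and Cazenave–Weissler (see [3]). We include proofs because we need non-integer powers and an approximation statement.

For a compact interval $I$, let $\Lambda(I)\in[0,\infty]$ be the best constant in

$$\int_I\phi(w_t)\,dt\le\Lambda(I)\int_{\mathbb R}\phi(s)\,ds\qquad(\phi\ge0\text{ Borel}). \tag{6}$$

Call $w$ *good* if, for every $T$, $\Lambda(I)\to0$ uniformly as $|I|\to0$ with $I\subset[0,T]$.

Almost every Brownian path is good. Indeed, its local time $\ell(t,s)$ is continuous and compactly supported on $[0,T]\times\mathbb R$, and $\Lambda([t_0,t_1])=\sup_s(\ell(t_1,s)-\ell(t_0,s))$.

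On $I=[t_0,t_1]$ put

$$X=L^p(I;L^\rho),\qquad X^1=L^p(I;W^{1,\rho}),\qquad Y=L^{p'}(I;L^{\rho'}),$$

and let $\mathcal Dg(t)=\int_{t_0}^tS(w_t-w_{t'})g(t')\,dt'$.

**Lemma 4.** *If $\Lambda=\Lambda(I)<\infty$, then*

$$\|S(w_t)f\|_X\lesssim\Lambda^{1/p}\|f\|_2,\qquad\|\mathcal Dg\|_{C(I;L^2)}\lesssim\Lambda^{1/p}\|g\|_Y,\qquad\|\mathcal Dg\|_X\lesssim\Lambda^{2/p}\|g\|_Y.$$

*Proof.* The first bound follows from (5) and (6). Its dual, applied on subintervals, gives the second bound and the continuity in time.

For $0\le a\in L^{p'}(I)$, the image of the measure $a(t)\,dt$ under $w$ has a density $\tilde a$. By (6) and duality, $\|\tilde a\|_{p'}\le\Lambda^{1/p}\|a\|_{p'}$. The Hardy–Littlewood–Sobolev inequality gives

$$\iint_{I^2}\frac{a_1(t)a_2(t')}{|w_t-w_{t'}|^{2/p}}\,dt\,dt'=\iint_{\mathbb R^2}\frac{\tilde a_1(s)\tilde a_2(s')}{|s-s'|^{2/p}}\,ds\,ds'\lesssim\Lambda^{2/p}\|a_1\|_{p'}\|a_2\|_{p'}.$$

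The third bound follows from this, (4) and duality. ∎

Let $\rho^*=\beta p/2$. Then

$$\frac{2\sigma}{\rho^*}+\frac1\rho=\frac1{\rho'},\qquad \frac d\rho-\frac d{\rho^*}=\frac d2-\frac1\sigma\in[0,1].$$

Hence $W^{1,\rho}\subset L^{\rho^*}$. Since also $(2\sigma+1)/p=1/p'$, Hölder's inequality gives

$$\big\||u|^{2\sigma}g\big\|_Y\lesssim\|u\|_{X^1}^{2\sigma}\|g\|_X. \tag{7}$$

Note that $F$ is $C^1$ on $\mathbb C\simeq\mathbb R^2$, with $|F'(z)|\lesssim|z|^{2\sigma}$.

Fix an even Schwartz function $\zeta\ge0$ with $\int\zeta=1$ and Fourier support in the unit ball. Let $J_n$ be convolution with $n^d\zeta(nx)$, and let $J_\infty$ be the identity. These operators are self-adjoint, contract every $L^r$ norm, and commute with $S(s)$ and $\nabla$. We write $(2_n)$ for equation (2) with $F(u)$ replaced by $J_nF(J_nu)$.

**Proposition 5.** *Let $w$ be good and let $\varphi\in H^1$.*

*(a) Equation (2) has a unique maximal solution $u$, defined on $[0,T^*)$. If $T^*<\infty$, then $\|u(t)\|_{H^1}\to\infty$ as $t\uparrow T^*$. The same holds for each $(2_n)$.*

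*(b) Let $T<T^*$, let $\varphi_k\to\varphi$ in $H^1$, and let $n_k\to\infty$, where $n_k=\infty$ is allowed. For large $k$, the solution $u_k$ of $(2_{n_k})$ with datum $\varphi_k$ exists on $[0,T]$, and $u_k\to u$ in $C([0,T];H^1)$.*

*(c) If $\sigma$ is an integer and $\varphi\in H^2$, then $u\in C([0,T^*);H^2)$.*

*Proof.* (a) Take a datum $f$ at time $t_0$ with $\|f\|_{H^1}\le B$. By Lemma 4 and (7), on the closed unit ball of $X^1$ the Duhamel map satisfies

$$\|\mathcal Tu\|_{X^1}\lesssim\Lambda^{1/p}B+\Lambda^{2/p},\qquad\|\mathcal Tu-\mathcal T\tilde u\|_X\lesssim\Lambda^{2/p}\|u-\tilde u\|_X,$$

uniformly in $n$. The ball is complete for the distance of $X$, by reflexivity. So there is a fixed point when $\Lambda\le\Lambda_0(B)$, and it lies in $C(I;H^1)$ by Lemma 4.

Any solution lies in the unit ball on short intervals, which gives uniqueness. Since $w$ is good, the existence time is bounded below when $B$ and $t_0$ are bounded. This gives the blow-up alternative. Below we decrease $\Lambda_0$ when necessary.

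(b) Take $B=1+\sup_{[0,T]}\|u\|_{H^1}$ and divide $[0,T]$ into finitely many intervals with $\Lambda\le\Lambda_0(B)$. By induction it suffices to treat one interval, on which $u_k(t_0)\to u(t_0)$ in $H^1$. For large $k$, both $u_k$ and $u$ lie in the unit ball of $X^1$.

Write $J=J_{n_k}$ and $z_k=Ju_k$. Lemma 4, (7) and absorption give

$$\|u_k-u\|_{X\cap L^\infty L^2}\lesssim\|u_k(t_0)-u(t_0)\|_2+\|JF(Ju)-F(u)\|_Y\to0.$$

In particular, $z_k\to u$ locally in measure. Next,

$$\nabla\big(JF(z_k)-F(u)\big)=J\big[F'(z_k)J\nabla(u_k-u)\big]+e_k,$$

where

$$e_k=J\big[F'(z_k)(J-1)\nabla u\big]+J\big[(F'(z_k)-F'(u))\nabla u\big]+(J-1)\nabla F(u).$$

The first and third terms of $e_k$ tend to $0$ in $Y$, by (7) and the strong convergence $J_{n_k}\to1$.

For the second term, the multipliers $A_k=F'(z_k)-F'(u)$ are uniformly bounded from $X$ to $Y$. By density it suffices to show that $A_kg\to0$ in $Y$ for bounded, compactly supported $g$. For each $\eta>0$,

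$$\|A_kg\|_Y\lesssim\eta\|g\|_Y+\|\mathbf 1_{\{|A_k|>\eta\}}g\|_X,$$

and the last term tends to $0$ by convergence in measure.

Thus $e_k\to0$ in $Y$. Lemma 4 and absorption now give $\nabla u_k\to\nabla u$ in $X\cap L^\infty L^2$.

(c) We have $|\nabla^2F(u)|\lesssim|u|^{2\sigma}|\nabla^2u|+|u|^{2\sigma-1}|\nabla u|^2$. The Gagliardo–Nirenberg inequality $\|\nabla u\|_r^2\lesssim\|u\|_{\rho^*}\|\nabla^2u\|_\rho$, with $\frac2r=\frac1{\rho^*}+\frac1\rho$, gives

$$\|\nabla^2F(u)\|_Y\lesssim\|u\|_{X^1}^{2\sigma}\|\nabla^2u\|_X.$$

So for $\Lambda\le\Lambda_0(B)$, the map $\mathcal T$ also preserves the closed subset $\{\|\nabla^2u\|_X\le\|f\|_{H^2}\}$ of the unit ball. Lemma 4 then gives $u\in C(I;H^2)$, and we iterate. ∎

## 3. Averages along the free flow

Fix $M>0$. In Sections 3 and 4, implicit constants depend only on $d,\sigma,\lambda,M$.

Let $n<\infty$ and $J=J_n$. Let $\mathcal H$ be the space of $L^2$ functions with Fourier support in $\{|\xi|\le n\}$. It embeds in $W^{k,r}$ for all $k\geq0$ and $2\le r\le\infty$, and $\Delta$ is bounded on it.

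### 3.1. Three functionals

Let $P(f)=\frac1p\|f\|_p^p$. Define an exponent $b$, the number $\alpha=\theta(b)$, and functionals $Q,R$ as follows.

| | $b$ | $\alpha$ | $Q(f)$ | $R(f)$ |
|---|---|---|---|---|
| $d\ge2$ | $p$ | $\beta/p$ | $\Vert f\Vert_p^{p-1}$ | $\Vert f\Vert_p^{p-2}$ |
| $d=1$ | $\infty$ | $1/2$ | $\Vert f\Vert_{p-1}^{p-1}$ | $\Vert f\Vert_{p-2}^{p-2}$ |

Both $P$ and $Q$ are $C^1$ on $\mathcal H$, and $DP(f)g=\langle F(f),g\rangle$. For $d\ge2$ we have $DQ(f)g=(p-1)\|f\|_p^{-1}\langle F(f),g\rangle$, with $DQ(0)=0$. For $d=1$ we have $DQ(f)g=(p-1)\langle|f|^{p-3}f,g\rangle$. In both cases,

$$\|F(f)\|_{b'}=Q(f),\qquad|DP(f)g|\le Q(f)\|g\|_b,\qquad|DQ(f)g|\lesssim R(f)\|g\|_b. \tag{8}$$

Say that a constant multiple of $\|f\|_r^m$ has *order* $m\theta(r)$. Then $P,Q,R$ have orders $\beta$, $\beta-\alpha$, $\beta-2\alpha$, respectively. Hypothesis (H) gives

$$0<\alpha\le1,\qquad0<\beta-2\alpha\le2. \tag{9}$$

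Indeed, for $d=1$ we have $\beta-2\alpha=\sigma-1\in[1,2]$. For $d\ge2$, the inequality $\alpha\le1$ is the condition $(d-2)\sigma\le2$. Also $\sigma\le\frac32$ in that case, so $\beta-2\alpha=\beta\sigma/(\sigma+1)\le\frac95$.

Suppose that

$$f\in\mathcal H,\qquad\|f\|_2\le M,\qquad\|\nabla f\|_2\le2N,\qquad N\ge1. \tag{10}$$

If $\Phi\in\{P,Q,R\}$ has order $\mu$, then (5) gives

$$\Phi(S(s)f)\lesssim N^\mu,\qquad\int_{\mathbb R}\Phi(S(s)f)^{2/\mu}\,ds\lesssim1. \tag{11}$$

By Hölder's inequality, for every $\ell>0$,

$$\int_{-\ell}^{\ell}\Phi(S(s)f)\,ds\lesssim\begin{cases}\ell^{1-\mu/2},&\mu\le2,\\ N^{\mu-2},&\mu\ge2.\end{cases} \tag{12}$$

### 3.2. The correctors

For $\Phi\in\{P,Q\}$ and a bounded, compactly supported function $a$, put

$$\Phi[a](f)=\int_{\mathbb R}a(s)\,\Phi(S(s)f)\,ds.$$

The derivative of $\Phi[a]$ in the direction $i\lambda J^2F(f)$ is

$$\mathcal N_\Phi[a](f)=\lambda\int_{\mathbb R}a(s)\,D\Phi(S(s)f)\big(iS(s)J^2F(f)\big)\,ds.$$

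Fix $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For $0<L\le1$ set

$$h(s)=|s|\,\chi(s/L).$$

Then $h''=2\delta_0+\kappa$ with $\kappa$ smooth. The functions $h$ and $\kappa$ are supported in $[-L,L]$, and

$$0\le h(s)\le|s|,\qquad|h'|\lesssim1,\qquad|\kappa|\lesssim L^{-1},\qquad|\kappa'|\lesssim L^{-2}. \tag{13}$$

**Lemma 6.** *Under (10),*

$$|\mathcal N_Q[h](f)|\lesssim L^{2-\beta/2}\,Q(f), \tag{14}$$

$$|\mathcal N_P[h'](f)|\lesssim N^{\beta+\alpha-2}\,Q(f), \tag{15}$$

$$P(f)^2\lesssim N^{\beta+\alpha}\,Q(f). \tag{16}$$

The essential point is that (14) contains no power of $N$.

*Proof.* By (4) and (8),

$$\|S(s)J^2F(f)\|_b\lesssim|s|^{-\alpha}Q(f). \tag{17}$$

*Proof of (14).* Use (8), (13) and (17), and then (9) and (12):

$$|\mathcal N_Q[h](f)|\lesssim Q(f)\int_{-L}^L|s|^{1-\alpha}R(S(s)f)\,ds\lesssim Q(f)\,L^{1-\alpha}L^{1-(\beta-2\alpha)/2}=L^{2-\beta/2}Q(f).$$

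*Proof of (15) when $\alpha<1$.* By (8), (13) and (17), it suffices to show that

$$\int_{-1}^1|s|^{-\alpha}Q(S(s)f)\,ds\lesssim N^{\beta+\alpha-2}.$$

By (11), the region $|s|\le N^{-2}$ contributes $O(N^{\beta-\alpha}N^{-2(1-\alpha)})$, which is the required size.

Now consider $|s|\ge N^{-2}$. If $\beta-\alpha\ge2$, then (12) bounds this contribution by $O(N^{2\alpha}N^{\beta-\alpha-2})$. If $\beta-\alpha<2$, apply (12) on dyadic shells. Since $\beta+\alpha>2$, the contribution is at most a constant times

$$\sum_{j\ge0}\big(2^jN^{-2}\big)^{1-(\beta+\alpha)/2}\lesssim N^{\beta+\alpha-2}.$$

*Proof of (15) when $\alpha=1$.* This is the energy-critical case, in which $b=p=\beta$. We have

$$\mathcal N_P[h'](f)=\lambda\langle G,iJ^2F(f)\rangle,\qquad G=\int h'(s)S(-s)F(S(s)f)\,ds.$$

The Sobolev inequality, the dual Strichartz inequality, (7) and (5) give

$$\|G\|_p\lesssim\|\nabla G\|_2\lesssim\|\nabla F(S(s)f)\|_{L_s^{p'}L^{\rho'}}\lesssim\|f\|_{H^1}^{p-1}\lesssim N^{\beta-1}.$$

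Since $\|J^2F(f)\|_{p'}\le Q(f)$, (15) follows.

*Proof of (16).* We have $pP(f)=\langle F(f),f\rangle\le Q(f)\|f\|_b\lesssim N^\alpha Q(f)$. Multiply this by the bound $P(f)\lesssim N^\beta$. ∎

## 4. The doubling estimate

Let $u$ solve $(2_n)$ with $w=W$ and a deterministic datum $f\in\mathcal H$, where $\|f\|_2\le M$. The function $v(t)=S(-W_t)u(t)$ solves the ordinary differential equation

$$v'=i\lambda S(-W_t)JF(JS(W_t)v)$$

in $\mathcal H$. Its right side is Lipschitz in $v$ on bounded sets, uniformly in $t$. With $z=Ju$,

$$\frac{d}{dt}\|v\|_2^2=2\lambda\langle iF(z),z\rangle=0.$$

So $u$ exists globally, is adapted, and conserves the $L^2$ norm. The paths of $v$ are $C^1$.

The kinetic energy $K=\frac12\|\nabla u\|_2^2=\frac12\|\nabla v\|_2^2$ satisfies

$$\frac{dK}{dt}=\lambda\langle-\Delta z,iF(z)\rangle=\lambda\langle F(z),i\Delta z\rangle. \tag{18}$$

**Lemma 7.** *With all functionals other than $K$ evaluated at $z(t)$,*

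$$d\,Q[h]=-Q[h']\,dW+\Big(Q+\tfrac12Q[\kappa]+\mathcal N_Q[h]\Big)dt, \tag{19}$$

$$d\big(K+\lambda P[h']\big)=-\lambda\big(2P+P[\kappa]\big)\,dW+\lambda\Big(\tfrac12P[\kappa']+\mathcal N_P[h']\Big)dt. \tag{20}$$

*The stochastic integrals are square-integrable martingales on bounded intervals.*

*Proof.* For $g\in\mathcal H$ put $\phi(s)=\Phi(S(s)g)$. This is a $C^1$ function of $s$, because $\Delta$ is bounded on $\mathcal H$. Set

$$\Psi(y,g)=\Phi[a](S(y)g)=\int a(s-y)\phi(s)\,ds.$$

For $a=h$,

$$\partial_y\Psi=-\int h'(s-y)\phi(s)\,ds,\qquad\partial_y^2\Psi=2\phi(y)+\int\kappa(s-y)\phi(s)\,ds.$$

For $a=h'$,

$$\partial_y\Psi=-2\phi(y)-\int\kappa(s-y)\phi(s)\,ds,\qquad\partial_y^2\Psi=-2\phi'(y)+\int\kappa'(s-y)\phi(s)\,ds.$$

In both cases $\Psi$, $\partial_y\Psi$, $\partial_y^2\Psi$ and $D_g\Psi$ are continuous. The process $Jv$ is adapted and $C^1$, so Itô's formula applies to $\Psi(W_t,Jv(t))=\Phi[a](z(t))$. Since $S(W_t)Jv'=i\lambda J^2F(z)$, it reads

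$$d\Psi=\partial_y\Psi\,dW+\tfrac12\partial_y^2\Psi\,dt+\mathcal N_\Phi[a](z)\,dt.$$

For $(\Phi,a)=(Q,h)$ this is (19).

For $(\Phi,a)=(P,h')$, the drift contains the term $-\phi'(W_t)=-\langle F(z),i\Delta z\rangle$. After multiplication by $\lambda$, it cancels (18) exactly. This gives (20).

By mass conservation and Bernstein's inequality, all integrands are bounded by deterministic constants depending on $n$ and $L$. This proves the last assertion. ∎

**Proposition 8.** *There are $L_0\in(0,1]$ and $C_0$, depending only on $d,\sigma,\lambda,M$, with the following property. If $0<L\le L_0$, $N\ge1$ and $\|\nabla f\|_2\le N$, then*

$$\mathbb P\Big(\sup_{t\le L^2}\|\nabla u(t)\|_2\ge2N\Big)\le C_0\big(L^{1/2}+N^{-1}\big).$$

*Proof.* Let

$$\tau=L^2\wedge\inf\{t:\|\nabla u(t)\|_2\ge2N\},\qquad\nu=\max(\beta-\alpha-2,\,0).$$

For $t\le\tau$, the function $z(t)$ satisfies (10). By (12) and (13), for such $t$,

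$$0\le Q[h]\lesssim LN^\nu,\qquad|Q[\kappa]|\lesssim L^{-1}N^\nu, \tag{21}$$

$$|P[h']|+L\,|P[\kappa]|+L^2|P[\kappa']|\lesssim N^{\beta-2}\le N. \tag{22}$$

*Step 1: the time spent concentrated.* By (14) and $\beta<4$, we can choose $L_0$, independently of $N$ and $n$, so that $|\mathcal N_Q[h]|\le\frac12Q$ for $L\le L_0$. Integrate (19) up to $\tau$ and take expectations. Using (21) and $\tau\le L^2$, we obtain

$$\frac12\,\mathbb E\int_0^\tau Q(z)\,dt\le\mathbb E\,Q[h](z(\tau))+\frac12\,\mathbb E\int_0^\tau|Q[\kappa](z)|\,dt\lesssim LN^\nu. \tag{23}$$

*Step 2: the kinetic energy.* Since $\beta\le3$ and $\alpha\le1$,

$$\beta+\alpha+\nu=\max(\beta+\alpha,\ 2\beta-2)\le4. \tag{24}$$

Combining (15) and (16) with (23) therefore gives

$$\mathbb E\int_0^\tau|\mathcal N_P[h'](z)|\,dt\lesssim LN^2,\qquad\mathbb E\int_0^\tau P(z)^2\,dt\lesssim LN^4.$$

Integrate (20) up to $\tau$. By (22), the boundary terms $P[h']$ and the time integral of $P[\kappa']$ are $O(N)$. By Itô's isometry and (22), the stochastic integral has second moment $O(LN^4+N^2)$. Hence

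$$\mathbb E\,|K(\tau)-K(0)|\lesssim N+LN^2+(LN^4+N^2)^{1/2}\lesssim N+L^{1/2}N^2.$$

On the event in the statement, $K(\tau)-K(0)\ge\frac32N^2$. Markov's inequality completes the proof. ∎

Inequality (24) fails when $d\sigma>3$. This is why the argument stops at $\sigma=3/d$.

## 5. Proofs of the main results

### Proof of Theorem 1

We may assume $\varphi\ne0$. Put $M=\|\varphi\|_2$, and let $u_n$ be the global solution of $(2_n)$ with datum $J_n\varphi$ constructed in Section 4.

*Uniform moments.* Fix $q\ge1$ and set $\eta=2^{-q-2}$. Choose $L\le L_0$ and $N_*\ge1$ such that $C_0(L^{1/2}+N_*^{-1})\le\eta$. Define $A>0$ by $e^{-AL^2}=\eta$. Let $N_0=\max(N_*,\|\nabla\varphi\|_2)$, and define stopping times

$$T_0=0,\qquad T_j=\inf\{t:\|\nabla u_n(t)\|_2\ge2^jN_0\}\quad(j\ge1).$$

On $\{T_j<\infty\}$, the process $u_n(T_j+\cdot)$ solves $(2_n)$ driven by $W_{T_j+\cdot}-W_{T_j}$. This path is a Brownian motion independent of $\mathcal F_{T_j}$. The new datum is $\mathcal F_{T_j}$-measurable and lies in $\mathcal H$, with $\|u_n(T_j)\|_2\le M$ and $\|\nabla u_n(T_j)\|_2\le2^jN_0$. Proposition 8 gives, on this event,

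$$\mathbb P\big(T_{j+1}-T_j\le L^2\,\big|\,\mathcal F_{T_j}\big)\le\eta,\qquad\text{hence}\qquad\mathbb E\big[e^{-A(T_{j+1}-T_j)}\,\big|\,\mathcal F_{T_j}\big]\le2\eta.$$

By induction, with the convention $e^{-\infty}=0$, we get $\mathbb E\,e^{-AT_j}\le2^{-(q+1)j}$. Thus $\mathbb P(T_j\le T)\le e^{AT}2^{-(q+1)j}$, and

$$\mathbb E\sup_{t\le T}\|\nabla u_n(t)\|_2^q\le\sum_{j\ge0}(2^{j+1}N_0)^q\,\mathbb P(T_j\le T)\le2^{q+1}e^{AT}N_0^q. \tag{25}$$

The right side does not depend on $n$.

*Removing the regularization.* Set

$$Z_T=\liminf_{n\to\infty}\ \sup_{t\le T}\|u_n(t)\|_{H^1}.$$

By (25), mass conservation and Fatou's lemma, $\mathbb EZ_T^q$ is bounded by the right side of (3). So almost surely $W$ is good and $Z_T<\infty$ for every $T$.

Fix such a path, and let $u$ be the maximal solution given by Proposition 5(a). By Proposition 5(b), $u_n\to u$ in $H^1$, locally uniformly on $[0,T^*)$. Hence

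$$\|u(t)\|_{H^1}\le Z_T\qquad\text{whenever }t\le T\text{ and }t<T^*.$$

The blow-up alternative forces $T^*=\infty$, and (3) follows. Adaptedness and mass conservation pass to the almost sure limit. Uniqueness and continuous dependence are contained in Proposition 5. ∎

### Proof of Corollary 2

First let $\gamma=0$. The process $\widetilde W_t=\varepsilon W_{t/\varepsilon^2}$ is a standard Brownian motion. A function $u$ solves (2) driven by $\varepsilon W$ if and only if $u(t/\varepsilon^2)$ solves (2) driven by $\widetilde W$ with coupling constant $\lambda/\varepsilon^2$. So Theorem 1 applies.

For general $\gamma$, fix $T$. By the Cameron–Martin theorem, the laws of $\int_0^\cdot\gamma+\varepsilon W$ and $\varepsilon W$ on $C([0,T])$ are equivalent. Existence and uniqueness of a solution on $[0,T]$ depend only on the restriction of the path to $[0,T]$. They therefore hold almost surely for both paths. Let $T$ run through the integers. ∎

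### Proof of Corollary 3

We use continuity with respect to the path, as in [15, 7, 9]. Since $H^2(\mathbb R^d)$ is an algebra for $d\le3$, the map

$$V(y,v)=i\lambda S(-y)F(S(y)v)$$

is continuous from $\mathbb R\times H^2$ to $H^2$. It is Lipschitz in $v$ on bounded sets, uniformly in $y$. For any continuous path $w$, equation (2) in $H^2$ is the ordinary differential equation $v'=V(w_t,v)$ for $v=S(-w_t)u$.

Let $\mathcal O$ be the set of paths $w\in C([0,T])$ with $w_0=0$ for which this equation has a solution on $[0,T]$ with $v(0)=\varphi$. If $w\in\mathcal O$ has solution $v$ and $w^k\to w$ uniformly, then by compactness

$$\sup_{t\le T}\|V(w_t^k,v(t))-V(w_t,v(t))\|_{H^2}\to0.$$

Gronwall's inequality shows that $w^k\in\mathcal O$ for large $k$, and that the corresponding solutions converge uniformly in $H^2$. So $\mathcal O$ is open, and $w\mapsto u$ is continuous from $\mathcal O$ to $C([0,T];H^2)$.

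By Theorem 1 and Proposition 5(c), $\mathbb P(W\in\mathcal O)=1$. The portmanteau theorem gives the first assertion, and the continuous mapping theorem gives the second. ∎
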